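\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Hopf bifurcations with infinitely many circles]{Degenerate Hopf bifurcations of maps generically create infinitely many invariant circles}
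\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hopf bifurcation of a fixed point of a diffeomorphism when the first Lyapunov coefficient vanishes. For vector fields this codimension two bifurcation creates at most two periodic orbits. We prove that for maps there is no bound. In a generic smooth family with two or more parameters, every such bifurcation is accumulated by parameters at which infinitely many attracting invariant circles surround the fixed point. The result extends to phase spaces of any dimension. The proof combines the controllability of Abel equations with the persistence of quasi-periodic circles.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

\subsection{Introduction}

The subject of this paper is the number of attractors that a fixed point of a diffeomorphism can create when it changes its stability. If an attracting fixed point of a planar homeomorphism becomes a repeller, it expels an attractor with the shape of a circle \cite{BGS}. Barge and Sanjurjo \cite{BS} extended this theorem on \emph{generalized Hopf bifurcations} to all dimensions and to a large class of attractors, and Barge and S\'anchez-Gabites \cite{BSG} have computed the cohomology of the expelled attractor in general. These results say nothing about the dynamics inside the attractor. The theorem of Neimark, Sacker and Ruelle--Takens \cite{RT,Ku} describes the attractor completely, as a single invariant circle, but it needs a nondegeneracy condition. We consider the first case in which that condition fails.

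\begin{definition}
Let $g$ be a smooth local diffeomorphism of $\R^2=\mathbb{C}$ fixing the origin, with multipliers $e^{\pm2\pi i\alpha}$, where $j\alpha\notin\Z$ for $1\leq j\leq6$. In suitable coordinates
\begin{equation}\label{eq:nf}
g(z)=z\,e^{\ell_1|z|^2+\ell_2|z|^4+2\pi i(\alpha+\beta_1|z|^2+\beta_2|z|^4)}+O(|z|^6)
\end{equation}
with real coefficients. The numbers $\ell_1,\ell_2$ are the \emph{Lyapunov coefficients}. The origin is a \emph{Chenciner point} if $\ell_1=0$.
\end{definition}

Chenciner points have codimension two, so they occur persistently in families with two parameters. For planar vector fields the corresponding bifurcation is that of Bautin and Takens \cite{Ta,Ku}: if $\ell_2\neq0$, no small perturbation has more than two periodic orbits near the equilibrium. For maps, Chenciner \cite{C1} proved that the same picture, with at most two invariant circles, is valid outside a string of thin regions of the parameter plane, the \emph{bubbles}. Inside the bubbles he found periodic orbits, invariant Cantor sets and homoclinic orbits \cite{C2,C3}; see also \cite{BM}. As far as we know, it was not known whether the number of circles around the fixed point stays bounded there.

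We show that it does not, and that it is infinite at many single parameters. In the following statement $\cF$ is the space of smooth $k$-parameter families of embeddings of the disk that fix the origin. A \emph{neutral circle} is a smooth Diophantine invariant circle with zero normal exponent, such as the circle at a quasi-periodic saddle-node bifurcation. Precise definitions are given below.

\begin{theorem*}
Let $k\geq2$. There is a residual set $\cR\subset\cF$ with the following property. Suppose that $f\in\cR$, that $\lambda_0$ is an interior parameter, and that either
\begin{enumerate}
\item $C=\{0\}$ and the origin is a Chenciner point of $f_{\lambda_0}$, or
\item $C$ is a neutral circle of $f_{\lambda_0}$.
\end{enumerate}
Then for all neighborhoods $B$ of $\lambda_0$ and $U$ of $C$ there is a Cantor set $\Sigma\subset B$ such that, for every $\lambda\in\Sigma$, the map $f_\lambda$ has in $U$ infinitely many pairwise disjoint normally attracting invariant circles that surround the origin. In case {\rm(1)}, $\Sigma$ can be chosen so that the origin is a hyperbolic sink if $\ell_2<0$ and a hyperbolic source if $\ell_2>0$.

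More generally, let $\cP_1,\cP_2,\dots$ be admissible properties (Definition~\ref{def:adm}). Then the same holds, for a residual set depending on them, with the circles replaced by pairwise disjoint annuli $A_1,A_2,\ldots\subset U$ such that $f_\lambda$ has the property $\cP_n$ in $A_n$.
\end{theorem*}

Roughly speaking, an admissible property is a robust phenomenon that can be produced by perturbing an integrable twist map. We deduce that generic degenerate Hopf bifurcations produce:
\begin{itemize}
\item Expelled attractors, in the sense of \cite{BS}, that contain infinitely many attracting circles.
\item Infinitely many chaotic attractors with the shape of a circle.
\item Arbitrarily fast growth of the number of periodic points.
\item Universal dynamics in the sense of Turaev.
\end{itemize}
We also obtain infinitely many attracting circles in phase spaces of every dimension.

Genericity is meant in the sense of Baire, in the $C^\infty$ topology. We make no claim about analytic families or about the measure of the set of parameters involved.

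Infinitely many attractors are known to coexist near homoclinic tangencies, by the work of Newhouse \cite{Ne} and, for generic families, of Berger \cite{Be}. Those attractors are periodic sinks. Ours are circles, each invariant under $f_\lambda$ itself and surrounding the fixed point, so they are the exact counterparts of the limit cycles counted by Bautin and Takens. The scheme of turning a degeneracy of finite codimension into one of infinite codimension is due to Gonchenko, Turaev and Shilnikov \cite{GTS} in the homoclinic setting; see \cite{GT} for conservative elliptic points. KAM circles were used as a persistent degeneracy by Asaoka \cite{As}. Chenciner \cite{C3} already studied resonances in the bubbles through an equation of pendulum type. The new observation here is that arbitrarily small perturbations realize at a resonance an Abel equation with two arbitrary periodic coefficients. For such equations Lins Neto \cite{LN} discovered that the number of periodic solutions is unbounded.

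\subsection{Preliminaries}

\subsubsection{Maps and families}
Smooth means $C^\infty$. Let $D\subset\R^2$ and $\Lambda\subset\R^k$ be the closed unit balls. We denote by $\cE$ the space of smooth orientation preserving embeddings $g:D\to\R^2$ with $g(0)=0$, and by $\cF$ the space of smooth maps $f:\Lambda\times D\to\R^2$ such that $f_\lambda=f(\lambda,\cdot)\in\cE$ for every $\lambda$. Both are open subsets of Fr\'echet spaces, and hence Baire spaces. A map $g$ lies in the closure of a subset of $\cE$ if, for each finite $r$, it can be $C^r$-approximated by elements of that subset. A small perturbation $g$ of one map $f_{\lambda_0}$ extends to the small perturbation $f_\lambda+g-f_{\lambda_0}$ of the family.

\subsubsection{Invariant circles}
We write $\T=\R/\Z$ and $R_\omega(\theta,y)=(\theta+\omega,y)$. The flow of a vector field $X$ is denoted by $\varphi^t_X$. Until Section~\ref{sec:7}, all circles and annuli in the phase space lie in $\inte(D)\setminus\{0\}$ and surround the origin. Annuli are open unless we say otherwise.

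An invariant $C^1$ circle is \emph{normally attracting} if it is normally hyperbolic and its normal bundle is contracted. Such a circle is an attractor and persists under $C^1$-small perturbations \cite{HPS}. If the dynamics on a circle is smoothly conjugate to a rotation, exponential contraction of the normal bundle suffices.

A number $\omega$ is \emph{Diophantine} if $|e^{2\pi ij\omega}-1|\geq\gamma|j|^{-\nu}$ for some $\gamma,\nu>0$ and all $j\neq0$. In that case every smooth function on $\T$ with zero mean equals $\psi(\theta+\omega)-\psi(\theta)$ for a unique smooth $\psi$ with zero mean. A \emph{neutral circle} of $g$ is the image of a smooth embedding $K$ of $\T$ such that, for some Diophantine $\omega$,
\[
g(K(\theta))=K(\theta+\omega),\qquad\int_\T\log\det Dg(K(\theta))\,d\theta=0.
\]
The integral does not depend on the coordinates used near the circle.

\subsubsection{Three general theorems}
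We shall use the following results.

\emph{The Chow--Rashevskii theorem} \cite[Chapter~5]{AS}. If some smooth vector fields on a connected manifold, together with their iterated brackets, span every tangent space, then any two points are joined by a finite chain of arcs of their orbits, run forwards or backwards.

\emph{Hamilton's implicit function theorem} \cite[Part~III, Theorem~3.3.1]{Ha}. Let $E(F,u)$ be a smooth tame map on an open subset of a product of tame Fr\'echet spaces, with values in a tame Fr\'echet space, and let $E(F_0,u_0)=0$. Suppose that near $(F_0,u_0)$ there are smooth tame maps $V(F,u)h$, linear in $h$, and $Q(F,u)\{h',h\}$, bilinear in $(h',h)$, such that
\[
D_uE(F,u)\,V(F,u)h=h+Q(F,u)\{E(F,u),h\}.
\]
Then there is a smooth tame map $F\mapsto u(F)$, defined near $F_0$ and with values near $u_0$, such that $E(F,u(F))=0$.

\emph{The Banach--Mazur theorem} \cite[Theorem~8.33]{Ke}. Two players choose in turn nonempty open subsets $\cO_1\supset\cO_1'\supset\cO_2\supset\cO_2'\supset\cdots$ of a topological space. If the second player has a strategy that forces $\bigcap_n\cO_n'$ to lie in a given set, then that set is residual.

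\subsection{Outline of the paper}
In Section~\ref{sec:2} we construct Abel equations with a periodic solution of arbitrary multiplicity (Proposition~\ref{prop:abel}). In Section~\ref{sec:3} we use them to show that a map with a neutral circle or a Chenciner point can be approximated by maps that are integrable on a whole annulus (Theorem~\ref{thm:int} and Corollary~\ref{cor:chen}). Section~\ref{sec:4} contains the applications. In Section~\ref{sec:5} we see that an integrable annulus gives rise to neutral circles that persist in families (Proposition~\ref{prop:pers}). The two constructions can therefore be alternated indefinitely, which proves the Main Theorem in Section~\ref{sec:6}. Section~\ref{sec:7} deals with higher dimensions.

\section{Abel equations and cycles of arbitrary multiplicity}\label{sec:2}

In this section we study the equation
\begin{equation}\label{eq:abel}
\frac{dY}{d\theta}=S(\theta,Y):=\eta Y+b(\theta)+\frac{c(\theta)}{Y},\qquad Y>0,
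\end{equation}
where the constant $\eta$ is given and the functions $b,c$ are at our disposal. In the variable $1/Y$ it is a cubic Abel equation. The next proposition is in the spirit of \cite{LN,Pa}. We need an exact statement about jets with $\eta$ prescribed, so we give a proof.

\begin{proposition}\label{prop:abel}
Let $\eta\in\R$ and let $q,r\geq1$ be integers. There are smooth $1/q$-periodic functions $b,c$ such that the solution $Y_0$ of \eqref{eq:abel} with $Y_0(0)=1$ is positive and $1/q$-periodic, and the return map $\Pi$ from $\theta=0$ to $\theta=1/q$ satisfies
\[
\Pi(x)=x+O(|x-1|^{r+1}).
\]
\end{proposition}

\begin{proof}
Let $\mathcal{J}\cong(0,\infty)^2\times\R^{r-1}$ be the manifold of $r$-jets at $1$ of increasing local diffeomorphisms $\phi$ with values in $(0,\infty)$. A vector field $v(x)\partial_x$ on $(0,\infty)$ induces a vector field on $\mathcal{J}$, by composing $\phi$ with its local flow. This correspondence preserves brackets, and the value of the induced field at the jet of $\phi$ is the jet of $v\circ\phi$.

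Since $[\partial_x,x^{-j}\partial_x]=-jx^{-j-1}\partial_x$, the Lie algebra generated by $\partial_x$ and $x^{-1}\partial_x$ contains $v\,\partial_x$ for every polynomial $v$ in $1/x$. These polynomials realize every $r$-jet at every point of $(0,\infty)$. Hence the induced fields span every tangent space of $\mathcal{J}$.

By the Chow--Rashevskii theorem, a finite chain of orbit arcs of the two generators joins the jet of the identity to the jet of $x\mapsto e^{-\eta/q}x$. We run through these arcs one after another, with smooth speeds supported in disjoint subintervals of $(0,1/q)$. This gives smooth functions $b_0,c_0$ with compact support in $(0,1/q)$ such that the time $1/q$ map of
\[
\frac{dx}{d\theta}=b_0(\theta)+\frac{c_0(\theta)}{x}
\]
is defined near $1$ and equals $e^{-\eta/q}x+O(|x-1|^{r+1})$. The function $Y=e^{\eta\theta}x$ solves \eqref{eq:abel} on $[0,1/q]$ with $b=e^{\eta\theta}b_0$ and $c=e^{2\eta\theta}c_0$. It remains to extend $b$ and $c$ periodically.
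\end{proof}

\begin{corollary}\label{cor:abel}
In the situation of Proposition~\ref{prop:abel} there is a smooth function $\widetilde S(\theta,Y)$, defined near the graph of $Y_0$ and $1/q$-periodic in $\theta$, such that $\widetilde S$ and $S$ have the same $r$-jet along this graph and all solutions of $dY/d\theta=\widetilde S(\theta,Y)$ near $Y_0$ are $1/q$-periodic.
\end{corollary}

\begin{proof}
Let $Y(\theta,x)$ be the solution of \eqref{eq:abel} with $Y(0,x)=x$. Take a smooth function $\zeta$ on $[0,1/q]$ that equals $0$ near $0$ and $1$ near $1/q$, and put
\[
\widetilde Y(\theta,x)=Y\bigl(\theta,\,x+\zeta(\theta)(\Pi^{-1}(x)-x)\bigr).
\]
Near $\theta=1/q$ this equals $Y(\theta,\Pi^{-1}(x))=Y(\theta-1/q,x)$, so $\widetilde Y$ extends to a smooth function that is $1/q$-periodic in $\theta$. At $x=1$ we have $\widetilde Y=Y_0$ and $\partial_x\widetilde Y=\partial_xY>0$. Thus the graphs of the functions $\widetilde Y(\cdot,x)$ foliate a neighborhood of the graph of $Y_0$. Let $\widetilde S$ be the slope of this foliation. At the point $(\theta,\widetilde Y(\theta,x))$ we have
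\[
\widetilde S-S=\zeta'(\theta)\,(\Pi^{-1}(x)-x)\,\partial_xY=O(|x-1|^{r+1}).\qedhere
\]
\end{proof}

\section{Integrable annuli}\label{sec:3}

In this section we show that a neutral circle can be thickened, by an arbitrarily small perturbation, into an annulus filled with invariant circles.

\begin{definition}
An annulus $A$ is an \emph{integrable annulus} of $g\in\cE$ if it is invariant and has smooth coordinates $(\theta,y)\in\T\times J$, with $J$ an open interval, in which $g$ is the twist map $T(\theta,y)=(\theta+y,y)$.
\end{definition}

All our perturbations are of the two following kinds.

\begin{lemma}\label{lem:cut}
Let $g\in\cE$ and let $C$ be the origin or a smooth circle.
\begin{enumerate}
\item Suppose that smooth maps $G_j$ converge to $g$ in $C^r$ on a neighborhood of $C$, and fix $0$ if $C=\{0\}$. Then for large $j$ there are $g_j\in\cE$, converging to $g$ in $C^r$, that agree with $G_j$ on a neighborhood of $C$ independent of $j$.
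\item Suppose that a smooth map $G$ has the same $r$-jet as $g$ at every point of $C$. Then $g$ can be $C^r$-approximated by maps in $\cE$ that agree with $G$ near $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) take $g+\chi\,(G_j-g)$ with a fixed cut-off function $\chi$. In (2) take $g+\chi_\delta\,(G-g)$, where $\chi_\delta$ is a cut-off at distance $\delta$ from $C$ whose derivatives of order $i$ are $O(\delta^{-i})$. By Taylor's formula the added term has $C^r$ norm $O(\delta)$.
\end{proof}

The next result is the usual Birkhoff normal form along a circle.

\begin{proposition}\label{prop:nf}
Let $\Gamma$ be a neutral circle of $g$ with rotation number $\omega$, and let $r\geq2$. There are coordinates $(\theta,y)$ near $\Gamma=\{y=0\}$ and polynomials $a(y)=O(y)$, $h(y)=O(y^2)$ such that $g$ has the same $r$-jet along $\Gamma$ as $R_\omega\circ\varphi^1_X$, where $X=a(y)\partial_\theta+h(y)\partial_y$.
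\end{proposition}

\begin{proof}
Take tubular coordinates with $g(\theta,0)=(\theta+\omega,0)$. The second component of $g$ is $d(\theta)y+O(y^2)$, where $d>0$ and $\int\log d=0$. Write $\log d(\theta)=\psi(\theta+\omega)-\psi(\theta)$. Replacing $y$ by $e^{-\psi(\theta)}y$ makes $d\equiv1$.

Suppose that the Taylor coefficients in $y$ of $g-R_\omega$ are independent of $\theta$ up to order $j-1$ in the first component and up to order $j$ in the second. This holds for $j=1$. Replacing $\theta$ by $\theta+u(\theta)y^j$ adds $u(\theta+\omega)-u(\theta)$ to the coefficient of $y^j$ in the first component. Replacing then $y$ by $y+v(\theta)y^{j+1}$ adds $v(\theta+\omega)-v(\theta)$ to the coefficient of $y^{j+1}$ in the second. Neither change affects the coefficients already normalized. As $\omega$ is Diophantine, both new coefficients can be made constant. By induction,
\[
g(\theta,y)=(\theta+\omega+P(y),\,y+Q(y))+O(y^{r+1})
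\]
with polynomials $P=O(y)$ and $Q=O(y^2)$.

Let $a=\sum_{j\geq1}a_jy^j$ and $h=\sum_{j\geq2}h_jy^j$. The coefficient of $y^j$ in the second component of $\varphi_X^1$ is $h_j$ plus a function of $h_2,\dots,h_{j-1}$. In the first component it is $a_j$ plus a function of $h$ and $a_1,\dots,a_{j-1}$. So we can choose first $h$ and then $a$ to match $Q$ and $P$ up to order $r$.
\end{proof}

\begin{theorem}\label{thm:int}
Let $\Gamma$ be a neutral circle of $g\in\cE$ and let $U$ be a neighborhood of $\Gamma$. Then $g$ is a limit in $\cE$ of maps that have an integrable annulus contained in $U$.
\end{theorem}

\begin{proof}
Fix $r\geq2$. We make finitely many perturbations, each of which can be taken arbitrarily $C^r$-small once the previous ones are fixed.

By Proposition~\ref{prop:nf} and Lemma~\ref{lem:cut}(2) we may assume that $g=R_\omega\circ\varphi_X^1$ near $\Gamma$. By Lemma~\ref{lem:cut}(1) we may change $\omega$, $a$ and $h$ slightly so that $\omega=p/q$ is rational, $a'(0)\neq0$ and $h''(0)\neq0$. The analytic vector field $(h/a)(y)\,\partial_y$ on the line then has a zero at $0$ with eigenvalue $\eta\neq0$. An analytic change of the variable $y$ turns it into $\eta y\,\partial_y$. In the new variable
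\[
X=m(y)\bigl(y\,\partial_\theta+\eta y^2\,\partial_y\bigr),\qquad m(0)\neq0.
\]

Let $b,c$ be given by Proposition~\ref{prop:abel} for these $\eta$, $q$ and $r$. For $\varepsilon>0$ put
\begin{equation}\label{eq:Xe}
X_\varepsilon=m(y)\Bigl(y\,\partial_\theta+\bigl(\eta y^2+\varepsilon b(\theta)y+\varepsilon^2c(\theta)\bigr)\partial_y\Bigr).
\end{equation}
The functions $b$ and $c$ may be very large, but they are fixed, so $X_\varepsilon\to X$ smoothly as $\varepsilon\to0$. By Lemma~\ref{lem:cut}(1) we may assume that $g=R_{p/q}\circ\varphi^1_{X_\varepsilon}$ on a neighborhood of $\Gamma$ that is contained in $U$ and independent of $\varepsilon$. In the region $y>0$ the substitution $y=\varepsilon Y$ gives
\[
X_\varepsilon=y\,m(y)\bigl(\partial_\theta+S(\theta,Y)\,\partial_Y\bigr).
\]
Thus, for every $\varepsilon$, the orbits of $X_\varepsilon$ are described by the same equation \eqref{eq:abel}. In particular $\Gamma_\varepsilon=\{y=\varepsilon Y_0(\theta)\}$ is a closed orbit, and it lies in the above neighborhood when $\varepsilon$ is small. We fix such an $\varepsilon$.

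Let $\widetilde X$ be obtained from $X_\varepsilon$ by replacing $S$ with the function $\widetilde S$ of Corollary~\ref{cor:abel}. The two vector fields have the same $r$-jet along their common orbit $\Gamma_\varepsilon$. By the variational equations, so do their time one maps. By Lemma~\ref{lem:cut}(2) we may assume that $g=R_{p/q}\circ\varphi^1_{\widetilde X}$ near $\Gamma_\varepsilon$.

The field $\widetilde X$ commutes with $R_{1/q}$, and each of its orbits near $\Gamma_\varepsilon$ is a circle invariant under $R_{1/q}$. For $x$ near $1$ let $t(x)\neq0$ be the time, positive or negative, in which $\theta$ increases by $1/q$ along the orbit of $(\theta,y)=(0,\varepsilon x)$. Then
\[
\Psi(s,x)=\varphi_{\widetilde X}^{\,q\,t(x)\,s}(0,\varepsilon x),\qquad s\in\T,
\]
defines smooth coordinates near $\Gamma_\varepsilon$, and $R_{1/q}\Psi(s,x)=\Psi(s+1/q,x)$. In these coordinates
\[
g(s,x)=(s+\Omega(x),x),\qquad\Omega(x)=\frac pq+\frac1{q\,t(x)}.
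\]
After a last perturbation, if necessary, $\Omega'(1)\neq0$. Taking $\Omega(x)$ as the second coordinate we obtain an integrable annulus.
\end{proof}

\begin{corollary}\label{cor:chen}
Suppose that the origin is a Chenciner point of $g\in\cE$ and let $U$ be a neighborhood of it. Then $g$ is a limit of maps with a neutral circle in $U$, and hence of maps with an integrable annulus in $U$. These maps can be chosen to have a hyperbolic sink at the origin if $\ell_2<0$ and a hyperbolic source if $\ell_2>0$.
\end{corollary}

\begin{proof}
Fix $r\geq6$. Multiplying \eqref{eq:nf} by a unimodular constant close to $1$ we make $\alpha$ irrational without changing $\ell_1$ or $\ell_2$. The Poincar\'e normal form then exists to every order. By Lemma~\ref{lem:cut} we may assume that, in smooth coordinates near the origin,
\[
g(z)=z\,e^{P(u)+2\pi iQ(u)},\qquad u=|z|^2,
\]
where $P,Q$ are real polynomials and $P(u)=\ell_2u^2+O(u^3)$. For small $u_0>0$ replace $P$ by
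\[
P_0(u)=P(u)-P(u_0)-P'(u_0)(u-u_0),
\]
and add to $Q$ a constant of size less than $u_0$ that makes $Q(u_0)$ Diophantine. These maps converge to $g$ as $u_0\to0$, so Lemma~\ref{lem:cut}(1) applies. Since $P_0(u_0)=P_0'(u_0)=0$, the circle $u=u_0$ is neutral. The multipliers at the origin have modulus $e^{P_0(0)}$, where $P_0(0)=\ell_2u_0^2+O(u_0^3)$. Now apply Theorem~\ref{thm:int}.
\end{proof}

\begin{definition}\label{def:adm}
A \emph{property} $\cP$ assigns to each annulus $A$ an open set $\cP(A)\subset\cE$, whose elements are said to have $\cP$ in $A$. It is \emph{admissible} if, whenever $A$ is an integrable annulus of $g$, the map $g$ is a limit of maps in $\cP(A)$ that agree with $g$ outside $A$.
\end{definition}

\begin{example}\label{ex:circle}
Having a normally attracting invariant circle in $A$ is an admissible property. It is open by persistence. In an integrable annulus $\T\times J$, take $y_0\in J$ and a function $\chi$ with compact support in $J$ that equals $1$ near $y_0$. For small $\varepsilon>0$ the circle $y=y_0$ is normally attracting for
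\[
(\theta,y)\longmapsto\bigl(\theta+y,\;y-\varepsilon\chi(y)(y-y_0)\bigr).
\]
\end{example}

\begin{remark}
Applying Example~\ref{ex:circle} in $N$ disjoint subannuli, we see that \emph{every} Chenciner point creates $N$ attracting circles under suitable arbitrarily small perturbations, whatever $N$ and $\ell_2$ are. By persistence the perturbed maps can be taken polynomial.
\end{remark}

\section{Applications of the Main Theorem}\label{sec:4}

In this section we apply the Main Theorem to generalized Hopf bifurcations and to three further admissible properties.

\subsection{Attractors expelled by a generalized Hopf bifurcation}

Suppose that the origin is an attractor of $f_{\lambda_0}$ with trapping region $W$, and a repeller of $f_\lambda$ for some nearby $\lambda$. The \emph{expelled attractor} $K_\lambda$ is obtained from $\bigcap_{j\geq0}f_\lambda^j(W)$ by removing the basin of repulsion of the origin. It has the shape of a circle \cite{BGS,BS}.

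If $j\alpha\notin\Z$ for $1\leq j\leq8$, the normal form \eqref{eq:nf} can be continued to a third Lyapunov coefficient $\ell_3$. It also extends smoothly to nearby parameters, with a constant term $\ell_0$ in the exponent, equal to the logarithm of the modulus of the multipliers \cite{Ku}. The hypotheses of the next theorem are satisfied at some parameter by a nonempty open set of families.

\begin{theorem}
Let $k\geq3$ and $f\in\cR$. Suppose that at an interior parameter $\lambda_0$ we have $\ell_0=\ell_1=\ell_2=0$ and $\ell_3<0$, and that $(\ell_0,\ell_1,\ell_2)$ has rank three there. Then there is a path $\lambda(t)$ with $\lambda(0)=\lambda_0$ such that the origin is an attractor for $t=0$ and a repeller for $t>0$, and such that $K_{\lambda(t)}$ contains infinitely many disjoint attracting circles for a sequence of values $t\to0$.
\end{theorem}

\begin{proof}
The origin is an attractor of $f_{\lambda_0}$ because $\ell_3<0$. Use $(\ell_0,\ell_1,\ell_2)$ as the first three coordinates of a chart centered at $\lambda_0$. At the parameters $(0,0,1/j,0,\dots,0)$ the origin is a Chenciner point with $\ell_2>0$. The Main Theorem gives parameters $\lambda_j\to\lambda_0$ with $\ell_0>0$ at which there are infinitely many disjoint attracting circles in $W$. Being compact invariant subsets of $W\setminus\{0\}$, these circles lie in $K_{\lambda_j}$. The polygonal path through the $\lambda_j$ stays in the convex region $\ell_0>0$, where the origin is a repeller.
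\end{proof}

\subsection{Chaotic attractors and periodic points}

Let $\T\times J$ be an integrable annulus of $g$ and let $p/q\in J$ be in lowest terms. Take a function $\chi$ with compact support in $J$ that equals $1$ near $p/q$, and a smooth $1/q$-periodic function $V$. Let $\varphi^t_H$ be the Hamiltonian flow of
\begin{equation}\label{eq:pend}
H(\theta,y)=\tfrac12(y-p/q)^2+\varepsilon\chi(y)V(\theta).
\end{equation}
The maps $g_\varepsilon=R_{p/q}\circ\varphi_H^1$ agree with $g$ outside a compact subannulus, converge to $g$ as $\varepsilon\to0$, and satisfy $g_\varepsilon^q=\varphi_H^q$. The second part of the next result is the analogue of a theorem of Kaloshin \cite{Ka} on Newhouse domains.

\begin{theorem}\label{thm:chaos}
Let $k\geq2$ and let $(a_j)$ be a sequence of positive numbers. For generic $f\in\cF$, every interior parameter with a Chenciner point is accumulated by parameters $\lambda$ at which the following hold in any prescribed neighborhood of the origin.
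\begin{enumerate}
\item The map $f_\lambda$ has infinitely many disjoint attractors with the shape of a circle and positive topological entropy. None of them is homeomorphic to a circle.
\item The number $N_j$ of hyperbolic periodic points of period $j$ satisfies $\limsup N_j/a_j=\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the open property that $A$ contains a compact annulus $W$ with $g(W)\subset\inte(W)$ and a transverse homoclinic orbit in $\inte(W)$. To see that it is admissible, take $V=\cos2\pi q\theta$ in \eqref{eq:pend}. For small $\varepsilon>0$ the maxima of $V$ give a hyperbolic periodic orbit of $g_\varepsilon$ whose consecutive points are joined by separatrices. Composing with a small local rotation about a point of a separatrix makes that point a transverse homoclinic point. Finally, push slightly inwards the two boundary circles of a compact annulus $W=\T\times[y_1,y_2]$ that contains the support of these changes in its interior.

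For a map with this property the inclusions $g^{j+1}(W)\subset g^j(W)$ are homotopy equivalences, since all these annuli surround the origin. So the attractor $\bigcap_jg^j(W)$ has the shape of a circle. It contains a horseshoe and has positive entropy, which is impossible for a homeomorphism of a circle.

Next, for each $n$, consider the open property that for some $q>n$ there are more than $na_q$ hyperbolic periodic points of period $q$ in $A$. It is admissible: choose $q>n$ and $V=\cos2\pi Nq\theta$ with $N>na_q$. The result follows from the Main Theorem applied to a sequence that alternates between the two kinds of properties.
\end{proof}

\subsection{Universal dynamics}

A \emph{renormalized iterate} of $g$ is a map $\psi^{-1}\circ g^j\circ\psi|_D$, where $j\geq1$ and $\psi$ is a smooth embedding of an open disk containing $D$ for which the composition is defined. The map $g$ is \emph{universal} if its renormalized iterates are dense among all smooth orientation preserving embeddings of $D$ in $\R^2$. Turaev \cite{Tu} proved that, for every finite $r$, each such embedding can be $C^r$-approximated by renormalized iterates of maps of the disk that are arbitrarily $C^r$-close to the identity.

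\begin{theorem}
Let $k\geq2$. For generic $f\in\cF$, every interior parameter with a Chenciner point is accumulated by parameters at which $f_\lambda$ is universal.
\end{theorem}

\begin{proof}
Let $(\mathcal{W}_n)$ be a countable base of nonempty open sets of embeddings. Let $\cP_n(A)$ be the open set of maps with a renormalized iterate in $\mathcal{W}_n$ such that $\psi(D)$ and its first $j$ images lie in $A$. It suffices to show that $\cP_n$ is admissible.

In \eqref{eq:pend} take $V=\theta^2/2$ near $\theta=0$ and $\sqrt\varepsilon/2\pi$ rational. Near $(0,p/q)$ the map $g_\varepsilon^q$ is then linearly conjugate to a rotation of finite order. Hence there are an integer $m$ and a disk $\Delta\subset A$ such that $\Delta,\dots,g_\varepsilon^{m-1}(\Delta)$ are disjoint and $g_\varepsilon^m$ is the identity on $\Delta$. For every diffeomorphism $h$ supported in $\Delta$ we have $(g_\varepsilon\circ h)^m=h$ on $\Delta$. By Turaev's theorem, applied in a smaller disk and followed by a cut-off, $h$ can be chosen arbitrarily close to the identity and with a renormalized iterate in $\mathcal{W}_n$.
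\end{proof}

\section{Persistence of neutral circles}\label{sec:5}

An integrable annulus is destroyed by most perturbations. In this section we see that, with two parameters, one of its circles can be made to survive as a neutral circle. The tool is R\"ussmann's translated curve theorem \cite{Ru}, which is also the basis of \cite{C1}. Since we need smooth dependence on the map, and an extension in Section~\ref{sec:7}, we include its derivation from Hamilton's theorem. This approach is due to Herman; see \cite{Bo}.

\begin{proposition}\label{prop:kam}
Let $\omega$ be Diophantine, $0<\delta<1$ and $A_\delta=\T\times[\omega-\delta,\omega+\delta]$. There is a smooth map $\Phi$ from a neighborhood of $T$ in $C^\infty(A_\delta,\T\times\R)$ to $\R^2$ such that:
\begin{enumerate}
\item If $\Phi(F)=0$, then $F$ has a neutral circle in $\inte(A_\delta)$ homotopic to $y=\omega$.
\item For $F_c(\theta,y)=(\theta+y,\,y+c_1+c_2(y-\omega))$ with $c\in\R^2$ small, we have $\Phi(F_c)=(c_1,\log(1+c_2))$.
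\end{enumerate}
\end{proposition}

\begin{proof}
We write $u_+(\theta)=u(\theta+\omega)$, and $e_1,e_2$ for the standard basis. We solve
\[
E(F,K,\tau):=F\circ K-K_+-\tau e_2=0
\]
for a curve $K$ near $K_0(\theta)=(\theta,\omega)$ and a number $\tau$ near $0$. The map $E$ is smooth tame and $E(T,K_0,0)=0$.

Let $M$ be the matrix with columns $K'$ and $e_2$, and define the functions $s,d$ by $M_+^{-1}DF(K)e_2=se_1+de_2$. At $(T,K_0)$ we have $M=I$ and $s=d=1$. Differentiating $E$ with respect to $\theta$ gives $DF(K)K'=K_+'+E'$. Hence the derivative of $E$ in the direction $(\dot K,\dot\tau)=(M\xi,\dot\tau)$ is
\[
M_+\left(\begin{pmatrix}1&s\\0&d\end{pmatrix}\xi-\xi_+-\dot\tau e_2\right)+\xi_1E'.
\]
The last term is a quadratic error of the kind allowed in Hamilton's theorem. It therefore suffices to solve, in a smooth tame way, the system
\begin{equation}\label{eq:lin}
\xi_1-(\xi_1)_++s\xi_2=h_1,\qquad d\,\xi_2-(\xi_2)_+-\dot\tau=h_2.
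\end{equation}
Write $d=\kappa\,\phi_+/\phi$, where $\kappa=\exp\int\log d$ and $\log\phi$ has zero mean, and put $\xi_2=\phi v$. The second equation becomes
\[
\kappa v-v_+=(h_2+\dot\tau)/\phi_+.
\]
Since $|\kappa-e^{2\pi ij\omega}|\geq\sqrt\kappa\,|1-e^{2\pi ij\omega}|$, the operator on the left has a smooth tame inverse on functions of zero mean, for all real $\kappa$ near $1$. This determines $v-\bar v$ in terms of $h_2$ and $\dot\tau$, where $\bar v$ is the mean of $v$. The mean of the second equation and the solvability condition for the first read
\[
(\kappa-1)\bar v=\int\frac{h_2+\dot\tau}{\phi_+},\qquad\int s\phi v=\int h_1.
\]
This is a linear system for the two numbers $\dot\tau$ and $\bar v$. At $(T,K_0)$ it is $\dot\tau=-\int h_2$, $\bar v=\int h_1$, so it is invertible nearby. Finally we take for $\xi_1$ the solution with zero mean of the first equation in \eqref{eq:lin}. All these operations are smooth tame.

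Hamilton's theorem now gives a solution $(K,\tau)$ depending smoothly on $F$. Put $\Phi(F)=(\tau,\int\log d)$. For a solution, $d=\det(M_+^{-1}DF(K)M)$, so $\int\log d=\int\log\det DF(K)$. This proves (1).

For $F=F_c$, the second component of $E=0$ shows that all nonconstant Fourier modes of $K_2$ vanish, because $1+c_2\neq e^{2\pi ij\omega}$ for $j\neq0$. The first component then gives $K_2=\omega$. Hence $\tau=c_1$, and (2) follows since $\det DF_c=1+c_2$.
\end{proof}

For open sets $B\subset\inte(\Lambda)$ and $U\subset\inte(D)$, let $\cN(B,U)$ be the \emph{interior} of the set of families $f\in\cF$ such that $f_\lambda$ has a neutral circle in $U$ for some $\lambda\in B$.

\begin{proposition}\label{prop:pers}
Suppose that $f\in\cF$, $\lambda_0\in B$ and $f_{\lambda_0}$ has an integrable annulus in $U$. Then $f$ is a limit of families in $\cN(B,U)$ that agree with $f$ for $\lambda\notin B$.
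\end{proposition}

\begin{proof}
In the coordinates $\T\times J$ of the annulus, choose a Diophantine $\omega$ and $\delta$ with $[\omega-\delta,\omega+\delta]\subset J$. Take $\chi$ with compact support in $J$ and equal to $1$ near this interval. For small $c\in\R^2$ the formula
\[
G_c(\theta,y)=\bigl(\theta,\;y+\chi(y)(c_1+c_2(y-\omega))\bigr)
\]
defines a diffeomorphism of the plane supported in the annulus. The function $\Theta(\lambda,c)=\Phi(G_c\circ f_\lambda|_{A_\delta})$ is smooth near $(\lambda_0,0)$, and $\Theta(\lambda_0,c)=(c_1,\log(1+c_2))$.

Let $\pi:\Lambda\to\R^2$ be a smooth map supported in $B$ which, near $\lambda_0$, is given by the first two coordinates of $\lambda-\lambda_0$. The families $f^\varepsilon_\lambda=G_{\varepsilon\pi(\lambda)}\circ f_\lambda$ converge to $f$ as $\varepsilon\to0$. The map $\lambda\mapsto\Phi(f_\lambda^\varepsilon|_{A_\delta})$ vanishes at $\lambda_0$. Its derivative there with respect to the first two coordinates is a fixed matrix plus $\varepsilon I$, which is invertible for all small $\varepsilon>0$. So this map has nonzero degree on a small closed two-dimensional disk in $B$ centered at $\lambda_0$. By continuity of $\Phi$, the corresponding map of every family close to $f^\varepsilon$ has a zero in that disk. Proposition~\ref{prop:kam}(1) gives $f^\varepsilon\in\cN(B,U)$.
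\end{proof}

\section{Proof of the Main Theorem}\label{sec:6}

By Example~\ref{ex:circle} it suffices to prove the statement for a sequence $(\cP_n)$ of admissible properties. We begin with the inductive step.

\begin{lemma}\label{lem:step}
Let $\cP$ be admissible, let $\rho>0$, and let $\cO\subset\cN(B,U)$ be open and nonempty. There are a nonempty open set $\cO'\subset\cO$, open balls $B_1,B_2$ of radius less than $\rho$ with disjoint closures contained in $B$, and disjoint annuli $A,U_1,U_2\subset U$ such that
\begin{enumerate}
\item $f_\lambda\in\cP(A)$ for all $f\in\cO'$ and $\lambda\in\overline{B_1}\cup\overline{B_2}$;
\item $\cO'\subset\cN(B_1,U_1)\cap\cN(B_2,U_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:int} there are $f\in\cO$ and $\lambda_1\in B$ such that $f_{\lambda_1}$ has an integrable annulus in $U$. Choose in it three disjoint integrable annuli $A,U_1,U_2$. Since $\cP$ is admissible, after a perturbation inside $A$ we may assume that $f_{\lambda_1}\in\cP(A)$. As $\cP(A)$ is open, there are an open neighborhood $\cO''\subset\cO$ of $f$ and an open neighborhood $B''\subset B$ of $\lambda_1$ such that all families in $\cO''$ have $\cP$ in $A$ at all parameters of $B''$.

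Take a function $\chi$ supported in $U_2$ and equal to $1$ on a smaller integrable annulus. Choose $\lambda_2\neq\lambda_1$ in $B''$, and add $\chi\,(f_{\lambda_1}-f_{\lambda_2})$ to every member of the family. If $\lambda_2$ is close enough to $\lambda_1$, the new family belongs to $\cO''$. For $i=1,2$ it has an integrable annulus in $U_i$ at the parameter $\lambda_i$.

Let $B_i$ be small balls around $\lambda_i$ with disjoint closures in $B''$. Proposition~\ref{prop:pers} moves the family into the open set $\cO''\cap\cN(B_1,U_1)$ without changing it at $\lambda_2$. A second application shows that
\[
\cO'=\cO''\cap\cN(B_1,U_1)\cap\cN(B_2,U_2)
\]
is nonempty.
\end{proof}

Call a family \emph{$(B,U)$-good} if there is a Cantor set $\Sigma\subset B$ such that, for each $\lambda\in\Sigma$, there are disjoint annuli $A_n\subset U$ with $f_\lambda\in\cP_n(A_n)$ for all $n$. We claim that the $(B,U)$-good families are residual in $\cN(B,U)$.

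We describe a strategy for the second player of the Banach--Mazur game in $\cN(B,U)$. Put $B_\emptyset=B$ and $U_\emptyset=U$. Before the $n$-th round, open sets $B_w$ and $U_w$ have been chosen for all words $w\in\{1,2\}^{n-1}$, and the move $\cO_n$ of the first player lies in every $\cN(B_w,U_w)$. The second player applies Lemma~\ref{lem:step}, with $\cP=\cP_n$ and $\rho=2^{-n}$, to each of these words in turn. This gives balls $B_{w1},B_{w2}\subset B_w$ and disjoint annuli $A_w,U_{w1},U_{w2}\subset U_w$. The player answers with the last of the open sets obtained, $\cO_n'$.

Let $f\in\bigcap_n\cO_n'$. The set
\[
\Sigma=\bigcap_{n\geq1}\ \bigcup_{w\in\{1,2\}^n}\overline{B_w}
\]
is a Cantor set in $B$. Each $\lambda\in\Sigma$ corresponds to an infinite word. If $w(n)$ denotes its initial segment of length $n-1$, then $f_\lambda\in\cP_n(A_{w(n)})$. These annuli are pairwise disjoint, because all those that come after $A_{w(n)}$ lie in $U_{w(n+1)}$. So $f$ is $(B,U)$-good, and the claim follows from the Banach--Mazur theorem.

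We now define $\cR$. Let $B$ range over the balls with rational center and radius in $\inte(\Lambda)$, and let $U$ range over the finite unions of such balls in $\inte(D)$. Let $\cV$ be one of three open sets: $\cE$, the maps with a hyperbolic sink at the origin, or the maps with a hyperbolic source there. Let $\cG(B,U,\cV)$ be the set of families $f$ for which there is a rational ball $B'\subset B$ with $f\in\cN(B',U)$ and $f_\lambda\in\cV$ for all $\lambda\in\overline{B'}$. This set is open, so its boundary is nowhere dense. We obtain $\cR$ by removing from $\cF$ all these boundaries and, for each $(B,U)$, the families in $\cN(B,U)$ that are not $(B,U)$-good. We have removed countably many meager sets, so $\cR$ is residual.

Let $f\in\cR$, $\lambda_0$ and $C$ be as in the statement. Shrinking the neighborhoods $B$ and $U$, we may assume that they belong to the countable collections above. In case (1) with $\ell_2\neq0$ choose $\cV$ according to the sign of $\ell_2$, and otherwise let $\cV=\cE$. By Corollary~\ref{cor:chen} or Theorem~\ref{thm:int}, $f_{\lambda_0}$ is a limit of maps $g_j\in\cV$ with an integrable annulus in $U$. The families $f_\lambda+g_j-f_{\lambda_0}$ converge to $f$. By Proposition~\ref{prop:pers}, applied in a small rational ball containing $\lambda_0$, each of them lies in the closure of $\cG(B,U,\cV)$. Hence so does $f$. Since $f$ is not on the boundary of this set, it belongs to it. Therefore $f$ is $(B',U)$-good for a ball $B'\subset B$ on which $f_\lambda\in\cV$. \qed

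\begin{remark}
The set $\cR$ cannot be taken open and dense. Suppose that a family has a Chenciner point with $\ell_2\neq0$. Making $\alpha$ irrational and cutting off the remainder of the parameter-dependent normal form, we get a $C^r$-close family that commutes with rotations near the bifurcation. Locally it has at most two invariant round circles. Every attractor in a small punctured neighborhood of the origin contains one of them, so the conclusion of the Main Theorem fails for this family.
\end{remark}

\section{A generalization: phase spaces of higher dimension}\label{sec:7}

In applications a Hopf bifurcation usually takes place on a two-dimensional center manifold, the remaining directions being contracted. The Main Theorem does not apply directly, since center manifolds are in general only finitely differentiable. Nevertheless its conclusion survives.

Let $\cF_n$ be the space of smooth $k$-parameter families of embeddings of the closed unit ball of $\R^n$ that fix the origin. We call the origin a \emph{Chenciner point} if two multipliers lie on the unit circle, the others lie inside it, and the restriction to a center manifold has the normal form \eqref{eq:nf} with $\ell_1=0$ and $j\alpha\notin\Z$ for $1\leq j\leq 6$.

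\begin{theorem}
Let $n\geq3$ and $k\geq2$. For generic $f\in\cF_n$ the following holds. If the origin is a Chenciner point at an interior parameter $\lambda_0$, then for all neighborhoods $B$ of $\lambda_0$ and $U$ of the origin there is a Cantor set of parameters in $B$ at which $f_\lambda$ has infinitely many disjoint normally attracting invariant circles in $U$.
\end{theorem}

\begin{proof}
We use tubular coordinates $(\theta,y,x)$ with $x\in\R^{n-2}$ and write $g=(g^\theta,g^y,g^x)$. We now call $\{x=0\}$ an \emph{integrable annulus} if on it
\[
g(\theta,y,0)=(\theta+y,y,0),\qquad\|\partial_xg^x\|<1.
\]
We call $\{y=0,\,x=0\}$ a \emph{neutral circle} if on it $g$ is a Diophantine rotation and
\[
\partial_yg^x=0,\qquad d:=\partial_yg^y>0,\qquad\int\log d=0,\qquad\|\partial_xg^x\|<1.
\]
Lemma~\ref{lem:cut} holds in every dimension. We shall also use the following fact. If $L$ is a smooth matrix function on $\T$ with $\|L\|_{C^0}<1$, then the operator $v\mapsto v_+-Lv$ is invertible on smooth functions, and its inverse is smooth tame in $L$ and the right-hand side. Indeed, the Neumann series converges with all its derivatives. Differentiating $v_+-Lv=h$ and interpolating gives
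\[
\|v\|_{C^j}\leq c_j\bigl(\|h\|_{C^j}+\|L\|_{C^j}\|h\|_{C^0}\bigr),
\]
with $c_j$ locally uniform in $L$. We check the three ingredients of Section~\ref{sec:6}.

\emph{From a Chenciner point to a neutral circle.} Fix $r\geq6$. Straightening the $r$-jet of a center manifold, we get smooth coordinates $(z,x)\in\R^2\times\R^{n-2}$ in which $\|\partial_xg^x(0)\|<1$ and $g^x(z,0)=O(|z|^{r+1})$. By Lemma~\ref{lem:cut}(2) we may assume that $g^x(z,0)=0$ near the origin. Any small perturbation of $g$ on the invariant surface $x=0$ extends to a small perturbation of $g$ that leaves $g^x$ unchanged. So Corollary~\ref{cor:chen}, whose proof is local, produces a neutral circle.

\emph{From a neutral circle to an integrable annulus.} As in Proposition~\ref{prop:nf} we make $d\equiv1$. Let $L=\partial_xg^x$ along the circle. Suppose that $g^x(\theta,y,0)=h(\theta)y^j+O(y^{j+1})$, as is the case for $j=2$. Replacing $x$ by $x-v(\theta)y^j$ changes $h$ into $h+Lv-v_+$, which vanishes for a suitable $v$. By induction $g^x(\theta,y,0)=O(y^{r+1})$, and by Lemma~\ref{lem:cut}(2) we may assume that the surface $x=0$ is invariant near the circle. Theorem~\ref{thm:int}, applied on this surface, produces an integrable annulus.

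\emph{Persistence.} We extend Proposition~\ref{prop:kam} to maps $F$ close to a map with an integrable annulus. We work on a compact tube around the circle $y=\omega$, $x=0$, so thin that $\|\partial_xF^x\|<1$ on it. We add an unknown $w:\T\to\R^{n-2}$ near $0$, put $W=e_2+(0,0,w)$, and let $M$ have columns $K',W,e_3,\dots,e_n$. Write
\[
M_+^{-1}DF(K)W=(s,d,E_2),\qquad E_2:\T\to\R^{n-2},
\]
and let $L$ be the lower right block of $M_+^{-1}DF(K)M$, of size $n-2$. We solve $E=0$ and $E_2=0$ together. Up to terms linear in $E'$ and $E_2$,
\[
M_+^{-1}DF(K)M=\begin{pmatrix}1&s&*\\0&d&*\\0&0&L\end{pmatrix}.
\]
So, modulo a quadratic error, the last block of the linearization of $E$ is
\[
L\xi_3-(\xi_3)_++\dot\tau w_+=h_3.
\]
It determines $\xi_3$ in terms of $h_3$ and $\dot\tau$. Substituting in the other two rows gives \eqref{eq:lin} with modified right-hand sides. Their dependence on $\dot\tau$ vanishes for $w=0$, so the system for $(\dot\tau,\bar v)$ is still invertible. The derivative of $E_2$ with respect to $w$ is $\dot w\mapsto L\dot w-d\,\dot w_+$. It is invertible because $\|L/d\|<1$, and this determines $\dot w$. Hence Hamilton's theorem applies.

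Put again $\Phi=(\tau,\int\log d)$. If $\Phi(F)=0$, the coordinates $K(\theta)+yW(\theta)+(0,0,x)$ exhibit a neutral circle. If $F$ preserves the surface $x=0$, then contraction in $x$ forces $K$ to lie in this surface, and $E_2=0$ reads $Lw=d\,w_+$, so $w=0$. The computation of $\Phi(F_c)$ is therefore unchanged. So is the proof of Proposition~\ref{prop:pers}, once $G_c$ is also cut off in $x$.

Finally, the circle of Example~\ref{ex:circle} is normally attracting in $\R^n$, since the action on its normal bundle is block triangular with contracting diagonal blocks. The argument of Section~\ref{sec:6} now applies to the property of having such a circle, with the annuli $A,U_1,U_2$ replaced by disjoint tubular neighborhoods of them.
\end{proof}

\end{document}
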